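\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\git}{/\!\!/}
\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
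\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Deformations of formal connections]{Any formal connection deforms to every admissible Newton polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue, for linear differential equations, of Grothendieck's conjecture on Newton polygons of $p$-divisible groups. A connection with a pole on the formal disc can be deformed, with constant Hodge polygon, to any Newton polygon lying between its own Newton and Hodge polygons. The proof rests on a purity theorem for families of connections. For any connected reductive group $G$, we also show that the $G$-connections of bounded pole order and fixed irregular type form an irreducible variety in which opers are dense, and we compute its codimension.
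\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\OO=\C[[t]]$, $F$ is its field of fractions, and $G$ is a connected complex reductive group. We fix Cartan and Borel subalgebras $\ft\subset\fb$ of its Lie algebra $\g$, and write $W$ for the Weyl group. This note determines the Newton polygons to which a given singular point of a linear differential equation can be deformed. The answer is the one that Grothendieck conjectured for $p$-divisible groups.

By a \emph{connection} we mean an operator $t\partial_t+A$ with $A\in\g(F)$, and we identify it with $A$. The gauge action of $G(F)$ is
\[g\cdot A=\Ad_g(A)-t(\partial_tg)g^{-1}.\]
We index coefficients by the order of the pole, $A=\sum_sA_st^{-s}$, and say that $A$ has \emph{order} $\le r$ if $A_s=0$ for $s>r$. Thus $\Conn_m=t^{-m}\g(\OO)$ is the space of connections of Poincar\'e rank at most $m$.

We use two facts from reduction theory, proved for reductive groups in \cite{BV} and \cite[\S4]{FH}. First, over any algebraically closed field of characteristic zero, and after adjoining a root of $t$, a connection is gauge equivalent to a \emph{canonical form}
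\[Q+C,\qquad Q=\sum_{s>0}Q_st^{-s},\quad Q_s\in\ft,\quad C\in\g,\quad [Q_s,C]=0.\]
The finite sum $Q$ is unique up to $W$ and is called the \emph{irregular type}. Second, for each $m$ there is an $N$ such that the irregular type of $A\in\Conn_m$ depends only on $A$ modulo $t^N$.

Accordingly, our subsets $Z\subset\Conn_m$ will be preimages of subsets $Z_N\subset\Conn_m/t^N\g(\OO)$. Closures, irreducible components and codimensions are those of $Z_N$, and we put $\dim Z=\dim Z_N-N\dim\g$. We regard $Z_N$ as a family of connections by taking Laurent polynomial representatives.

Suppose now that $G=GL_n$. A \emph{polygon} is a sequence of rational slopes $\lambda_1\ge\dots\ge\lambda_n\ge0$. We put $\lambda(k)=\lambda_1+\dots+\lambda_k$, and write $\lambda\le\lambda'$ if $\lambda(k)\le\lambda'(k)$ for all $k$. An index $1\le k\le n$ is a \emph{break} of $\lambda$ if $\lambda_k>\lambda_{k+1}$, where $\lambda_{n+1}=0$. We call $\lambda$ a \emph{Newton polygon} if $\lambda(k)\in\Z$ at every break, and a \emph{Hodge polygon} if all its slopes are integers.

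A connection $A$ has a Newton polygon $\nu_A$, whose slopes are the pole orders of the diagonal entries of $Q$. (An entry with no pole gives slope $0$.) It also has a Hodge polygon $\mu_A$, whose slopes are the pole orders of the entries of the Smith form of $A$. Equivalently, $\mu_A(k)$ is the largest pole order of a minor of $A$ of size at most $k$. The polygon $\mu_A$ does not change if we add an element of $\gl_n(\OO)$ to $A$, or multiply $A$ on either side by $GL_n(\OO)$. Set
\[M_\mu=\{A\mid\mu_A=\mu\},\qquad M_{\mu,\nu}=\{A\in M_\mu\mid\nu_A=\nu\}.\]
A Newton polygon $\nu$ is \emph{admissible} for a Hodge polygon $\mu$ if $\nu\le\mu$ and, when $\mu_n>0$, also $\nu(n)=\mu(n)$. Our main result is

\begin{thm}\label{main}
The set $M_{\mu,\nu}$ is non-empty if and only if $\nu$ is admissible for $\mu$. In that case it is locally closed in $M_\mu$, of pure codimension
\[\sum_{k=1}^n\bigl(\mu(k)-\lfloor\nu(k)\rfloor\bigr),\]
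and its closure in $M_\mu$ is the union of the $M_{\mu,\nu'}$ with $\nu'\le\nu$.
\end{thm}

In particular, let $\nu$ be any Newton polygon with $\nu_A\le\nu\le\mu_A$. Then $A$ belongs to a family over a smooth curve in which only finitely many coefficients vary, the Hodge polygon is constant, and every other member has Newton polygon $\nu$. The main ingredient of the proof is a purity theorem.

\begin{thm}\label{purity}
Let $S$ be an irreducible affine variety and let $A\in\gl_n(\C[S]\ls t)$. Write $\nu_x$ for the Newton polygon at $x\in S$, and $\lambda$ for the one at the generic point. Then $\nu_x\le\lambda$ for all $x$. For every break $k$ of $\lambda$, the set $\{x\mid\nu_x(k)<\lambda(k)\}$ is closed, and it is either empty or of pure codimension one.
\end{thm}

For general $G$ we consider the finer strata on which the irregular type itself is fixed. Put $\zeta_s=\exp(2\pi\sqrt{-1}\,s)$. If $Q$ is the irregular type of a connection defined over $F$, Galois invariance provides $w\in W$ with
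\begin{equation}\label{galois}
wQ_s=\zeta_sQ_s\qquad\text{for all }s.
\end{equation}
Let $W_0\subset W$ be the stabilizer of $Q$, and put $\df(Q)=\dim\ft-\dim(\ft/W_0)^w$. Let $\Irr(Q)$ be the sum, over all roots $\alpha$, of the pole orders of $\alpha(Q)$.

\begin{thm}\label{types}
Let $m\ge1$, and let $Q$ be an irregular type of order $\le m$ satisfying \eqref{galois}. The set $Z_Q\subset\Conn_m$ of connections of irregular type $Q$ is closed and irreducible, of codimension
\[m\dim\fb-\tfrac12\bigl(\Irr(Q)-\df(Q)\bigr).\]
The connections for which $A_m$ is a regular element of $\g$ are dense in $Z_Q$.
\end{thm}

For $p$-divisible groups, purity is due to de Jong and Oort \cite{dJO}, with a refinement for a single break by Yang \cite{Ya}. Grothendieck's conjecture was proved by Oort \cite{Oo}, and its version for loop groups by Viehmann \cite{Vi1}. We take from this theory the method of deducing closure relations from purity and a dimension bound (see \cite[\S5]{Vi2}). For connections, the semicontinuity $\nu_x\le\lambda$ is known; see the appendix of \cite{An}, and note that the case of the irregularity goes back to Deligne. To our knowledge, neither its converse nor purity was known for families which are not assumed integrable in the direction of the parameters.

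\begin{rmk}
A connection with regular $A_m$ is $G(\OO)$-equivalent to an oper \cite[\S2]{FZ}, and Frenkel and Zhu proved that every connection has an oper structure after a meromorphic gauge transformation. Theorem \ref{types} says that every connection is a limit of opers with the same irregular type and the same bound on the pole. Their results on deformed affine Springer fibers are used in \S\ref{s:sing}.
\end{rmk}

\begin{rmk}
For the adjoint action, the counterparts of Theorem \ref{types} are the codimension formula of \cite{GKM}, the flatness theorem of \cite{BKV}, and the density of regular points in affine Springer fibers \cite{Ng}. They rely on the characteristic polynomial, which is not a gauge invariant.
\end{rmk}

\begin{rmk}
For $Q=0$ we find that the regular singular connections form an irreducible subvariety of $\Conn_m$ of codimension $m\dim\fb$. For $GL_n$ and $m=1$, framed connections of this kind with fixed exponents were parametrized by Kontsevich and Szab\'o \cite{KS} and by Corr\^ea \cite{Co}. In all our statements the formal monodromy is allowed to vary.
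\end{rmk}

\section{The dimension bound in the case of a regular singularity}

In this section and the next one $G=GL_n$.

\begin{prop}\label{rs}
The set of connections with $\mu_A\le\mu$ and $\nu_A=0$ has dimension at most $\sum_{k<n}\mu(k)$.
\end{prop}

\begin{proof}
Let $B$ be the group of upper triangular matrices, $\fb$ its Lie algebra, and $\fn=[\fb,\fb]$. Put $m=\mu_1$ and
\[\cN=\{x\in t^{-1}\fn[t^{-1}]\mid\mu_x\le\mu\}.\]
The map $x\mapsto(1+x)G(\OO)$ from $\cN$ to the affine Grassmannian $\Gr=G(F)/G(\OO)$ is injective. The matrix $1+x$ has Smith form $\diag(t^{-\eta_i})$, where $\eta_1\ge\dots\ge\eta_n$, $\sum\eta_i=0$ and $\eta_1+\dots+\eta_k\le\mu(k)$. There are finitely many such $\eta$. By \cite[Theorem 3.2]{MV}, the points of $\Gr$ represented by unipotent upper triangular matrices with this Smith form make up a variety of dimension $\sum_{k<n}(\eta_1+\dots+\eta_k)$. Hence $\dim\cN\le\sum_{k<n}\mu(k)$.

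A connection with $\nu_A=0$ is $G(F)$-equivalent to a constant matrix, so it preserves a full flag. By the Iwasawa decomposition it is $G(\OO)$-equivalent to an element of $\fb(F)$ (cf.\ \cite[\S3]{KS}). The diagonal entries lie in $\OO$, because the subquotients are regular singular. So the set in question is $G(\OO)\cdot(\cN+\fb(\OO))$. It suffices to show, for each irreducible component $\cV$ of $\cN$ and each $N\ge mn$, that $G(\OO)\cdot(\cV+\fb(\OO))$ has dimension $\dim\cV+Nn^2$ modulo $t^N$.

This dimension is the rank of the differential of the action map at $(1,A)$, for a general $A\in\cV+\fb(\OO)$. We may assume that the polar part of $A$ is a smooth point of $\cV$, with tangent space $T$, and that no two diagonal entries of $A_0$ differ by an integer. Put $\nabla=t\partial_t+\ad A$. The image of the differential is the reduction modulo $t^N$ of
\[E=T+\fb(\OO)+\nabla\g(\OO).\]
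The connected group $B(\OO)$ preserves $\cN+\fb(\OO)$, and hence its component $\cV+\fb(\OO)$. Therefore $\nabla\fb(\OO)\subset T+\fb(\OO)$.

Filter $(\g/\fb)(F)$ by the height of the roots; there are $n-1$ steps. The operator $\nabla$ preserves the filtration. On the associated graded it is a sum of operators $t\partial_t+a$, with $a\in\OO$ and $a(0)\notin\Z$, and these are bijective on every $t^j\OO$. Put $L=(\g/\fb)(\OO)$. It follows that $\nabla$ is bijective on $(\g/\fb)(F)$, that $\nabla L$ and $L$ have the same associated graded, and that $\nabla^{-1}(t^NL)\subset t^{N-m(n-1)}L\subset t^mL$.

The bijectivity gives $E\cap\fb(F)=T+\fb(\OO)$. If $y\in t^N\g(\OO)$, there is $\xi\in t^m\g(\OO)$ with $y-\nabla\xi\in\fb(F)\cap\g(\OO)$, so $y\in E$. Finally, the image of $E$ in $(\g/\fb)(F)$ is $\nabla L$, and $\dim\nabla L/t^NL=\dim L/t^NL$. Thus $\dim E/t^N\g(\OO)=\dim T+Nn^2$.
\end{proof}

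\section{Newton strata}

We now deduce Theorem \ref{main} from Theorem \ref{purity} and from the fact that $\nu_A$ is admissible for $\mu_A$ (Lemma \ref{mazur}). Both are proved in the next section.

\begin{lem}\label{chain}
In the situation of Theorem \ref{purity}, let $\nu$ be a Newton polygon. Then $S_{\le\nu}=\{x\mid\nu_x\le\nu\}$ is closed. The codimension of each of its components is at most the number of pairs of integers $(k,j)$ with $1\le k\le n$ and $\nu(k)<j\le\lambda(k)$.
\end{lem}

\begin{proof}
We use induction on the number of pairs. If $\lambda\le\nu$, then $S_{\le\nu}=S$. Otherwise $\lambda(k)>\nu(k)$ at some break $k$ of $\lambda$, because $\nu$ is concave and non-decreasing. Then $S_{\le\nu}$ lies in the hypersurface $\{\nu_x(k)<\lambda(k)\}$. For the generic polygon of any component of this hypersurface, the pair $(k,\lambda(k))$ is lost and no new pair appears.
\end{proof}

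\begin{lem}\label{contract}
Let $Z\subset\Conn_m$ be a non-empty closed set which is stable under $G(\OO)$ and under the substitutions $t\mapsto ct$, $c\in\C^\times$. Then $Z$ contains a connection with zero Newton polygon.
\end{lem}

\begin{proof}
Every connection over $F$ extends to an algebraic connection on $\mathbb G_m$ with a regular singularity at $t=\infty$ \cite[\S2.4]{Ka2}. Choosing a logarithmic lattice at $\infty$, we can write a given $A\in Z$ as $g\cdot P$, with $g\in G(F)$ and $P\in\g[t^{-1}]$. By the Birkhoff decomposition, $g=g_1t^\eta g_2$ with $g_1\in G(\OO)$, $g_2\in G(\C[t^{-1}])$ and $\eta$ a coweight. Replacing $P$ by $g_2\cdot P\in\g[t^{-1}]$, we get $t^\eta\cdot P\in Z$.

Now substitute $ct$ for $t$ and apply the constant gauge transformation $c^{-\eta}$. This gives $t^\eta\cdot P(ct)\in Z$. The limit as $c\to\infty$ is $t^\eta\cdot P_0$, which has zero Newton polygon.
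\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The polar parts of the elements of $M_\mu$ form a single orbit of $G(\OO)\times G(\OO)$. Its tangent space at $\diag(t^{-\mu_i})$ consists of the polar parts whose $(i,j)$ entry has order $\le\max(\mu_i,\mu_j)$. So $M_\mu$ is irreducible, and
\[\dim M_\mu=\sum_i(2n-2i+1)\mu_i=\sum_{k\le n}\mu(k)+\sum_{k<n}\mu(k).\]
Let $\nu$ be admissible, and put
\[M_{\mu,\le\nu}=\{A\in M_\mu\mid\nu_A\le\nu\},\qquad d(\nu)=\sum_{k<n}\mu(k)+\sum_{k\le n}\lfloor\nu(k)\rfloor.\]
All Newton polygons on $M_\mu$ are $\le\mu$. By Lemma \ref{chain}, $M_{\mu,\le\nu}$ is closed in $M_\mu$, and each of its components has dimension at least $d(\nu)$.

For the opposite inequality, let $Z$ be a component of the closed set $\{A\mid\mu_A\le\mu,\ \nu_A\le\nu\}$. The groups $G(\OO)$ and $\C^\times$ are connected, so they preserve $Z$. By Lemma \ref{contract} the subset $\{\nu_A=0\}$ of $Z$ is non-empty. By Lemma \ref{chain} its codimension in $Z$ is at most $\sum_k\lfloor\nu(k)\rfloor$. Proposition \ref{rs} now gives $\dim Z\le d(\nu)$. Hence $M_{\mu,\le\nu}$ has pure dimension $d(\nu)$.

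If $\nu'\le\nu$ and $\nu'\ne\nu$, then $\nu'(k)<\nu(k)$ at some break of $\nu$, and so $d(\nu')<d(\nu)$. There are finitely many such $\nu'$. Therefore $M_{\mu,\nu}$ is open and dense in $M_{\mu,\le\nu}$.

It remains to see that $M_{\mu,\le\nu}$ is non-empty. Let $E_{ij}$ be the matrix units. If $\mu_n=0$, take $A=\sum_{i<n}t^{-\mu_i}E_{i,i+1}$, for which $\nu_A=0$. If $\mu_n>0$, add the term $t^{-\mu_n}E_{n,1}$. A diagonal gauge transformation by fractional powers of $t$ makes these $n$ entries equal to $t^{-\mu(n)/n}$, and adds a constant diagonal matrix. By Lemma \ref{mazur}, $\nu_A(k)\le k\mu(n)/n\le\nu(k)$ for all $k$.
\end{proof}

\section{Proof of Theorem \ref{purity}}

The polygons $\nu_A$ and $\mu_A$ make sense for matrices of Puiseux series over any algebraically closed field containing $\C$, and the next lemma holds in that generality. Let $\lambda$ be a polygon and $k$ a break of $\lambda$. If $A$ has irregular type $Q$ and $\nu_A\le\lambda$, let $c_{\lambda,k}(A)$ be the coefficient of $t^{-\lambda(k)}$ in $\tr\Lambda^kQ$. Then
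\begin{equation}\label{nonzero}
c_{\lambda,k}(A)\ne0\iff\nu_A(k)=\lambda(k).
\end{equation}
Indeed, if $\nu_A(k)=\lambda(k)$, then $k$ is a break of $\nu_A$, and exactly one product of $k$ diagonal entries of $Q$ has a pole of order $\lambda(k)$. Otherwise none has.

Part (b) below is the analogue of Mazur's inequality. Our use of it is modeled on Katz's treatment of $F$-crystals \cite{Ka1}.

\begin{lem}\label{mazur}
{\rm(a)} If $\nu_A\le\lambda$ and $\mu_A\le\lambda$, then $c_{\lambda,k}(A)$ is the coefficient of $t^{-\lambda(k)}$ in $\tr\Lambda^kA$.

{\rm(b)} We have $\nu_A\le\mu_A$. If all slopes of $\mu_A$ are positive, then $\nu_A(n)=\mu_A(n)$.
\end{lem}

\begin{proof}
(a) Conjugation does not change $\tr\Lambda^k$. If we add a matrix without poles to a matrix with Hodge polygon $\le\lambda$, then $\tr\Lambda^k$ changes by terms of order at most $\lambda(k-1)<\lambda(k)$.

By the Cartan decomposition, we can pass from $A$ to its canonical form $Q+C$ by three gauge transformations $g_1$, $t^\eta$, $g_2$, where $g_1^{\pm1}$ and $g_2^{\pm1}$ have no poles. Each step is a conjugation followed by the addition of a matrix without poles. Of the four matrices involved, the first two have Hodge polygon $\mu_A$, and the last two have Hodge polygon $\mu_{Q+C}=\nu_A$. So they all give the same coefficient as $Q$.

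(b) Let $\lambda$ be the least polygon above both $\nu_A$ and $\mu_A$. At a break $k$ of $\lambda$ we have $\lambda(k)=\max(\nu_A(k),\mu_A(k))$. If $\lambda(k)>\mu_A(k)$, then $c_{\lambda,k}(A)$ is zero by (a) and non-zero by \eqref{nonzero}. Hence $\lambda$ agrees with $\mu_A$ at all its breaks, and $\nu_A\le\lambda=\mu_A$. If all slopes of $\mu_A$ are positive, then $n$ is a break and $\det A$ has a pole of order exactly $\mu_A(n)$. Now apply (a) and \eqref{nonzero} with $k=n$.
\end{proof}

The next two lemmas will be used again for arbitrary $G$. From now on $R=\kappa[[z]]$, where $\kappa\supset\C$ is an algebraically closed field, and $K=\kappa\ls z$. A connection with coefficients in $R$ has a generic fiber over $\overline K$ and a special fiber over $\kappa$. The letter $u$ denotes a root of $t$.

\begin{lem}\label{extend}
Let $A\in\g(R\ls u)$. After replacing $z$ and $u$ by suitable roots, $A$ is $G(R\ls u)$-equivalent to a connection whose generic fiber is $G(\overline K[[u]])$-equivalent to a canonical form.
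\end{lem}

\begin{proof}
Choose $u$ and $g\in G(\overline K\ls u)$ so that $g^{-1}\cdot A$ is a canonical form. The point $gG(\overline K[[u]])$ of the affine Grassmannian is defined over a finite extension of $K$, which we may take to be $K$. It extends to an $R$-point, since the affine Grassmannian is ind-projective. Every $G$-bundle over $R[[u]]$ is trivial, so this $R$-point lifts to some $g'\in G(R\ls u)$. Take $g'^{-1}\cdot A$.
\end{proof}

\begin{lem}\label{valuative}
Let $S$ be an irreducible variety and $D$ an affine variety. Let $\varphi:S(\Omega)\to D(\Omega)$ be maps given for all algebraically closed fields $\Omega\supset\C$, compatibly with $\C$-homomorphisms of fields. Suppose that for every dominant $R$-point of $S$, the value of $\varphi$ at the generic point lies in $D(R)$ and reduces to its value at the closed point. Then the fibers of $\varphi$ over $D(\C)$ are closed, and their components have codimension at most $\dim D$.
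\end{lem}

\begin{proof}
By Galois invariance, the value of $\varphi$ at the generic point of $S$ is a rational map $\psi$ from the normalization $\widetilde S$ to $D$. The local ring of any non-generic point of $\widetilde S$ is dominated by a discrete valuation ring of $\C(S)$, and this ring has a local embedding into some $R$. Applying the hypothesis to the points of codimension one, we see that $\psi$ is regular. Applying it to all points, we see that $\psi$ agrees with $\varphi$ everywhere. The lemma follows because $\widetilde S\to S$ is finite and surjective.
\end{proof}

The hypothesis of Lemma \ref{valuative} may be checked after replacing $z$ by a root.

\begin{proof}[Proof of Theorem \ref{purity}]
Pull the family back along a dominant $R$-point of $S$ and apply Lemma \ref{extend}. We get a matrix $A'$ over $R\ls u$ whose generic fiber has Hodge polygon $\lambda$. Pole orders of minors cannot increase under reduction, so the special fiber has Hodge polygon $\le\lambda$. By Lemma \ref{mazur}(b) its Newton polygon is $\le\lambda$. Every non-generic point of $S$ is the image of the closed point of such an $R$-point, so $\nu_x\le\lambda$ for all $x$.

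By Lemma \ref{mazur}(a), in both fibers $c_{\lambda,k}$ is given by the coefficient of $t^{-\lambda(k)}$ in $\tr\Lambda^kA'$, which is an element of $R$. So Lemma \ref{valuative} applies to $\varphi=c_{\lambda,k}$ and $D=\mathbb A^1$. By \eqref{nonzero}, the zero fiber is $\{\nu_x(k)<\lambda(k)\}$, and it does not contain the generic point.
\end{proof}

This completes the proof of Theorem \ref{main} as well.

\section{Connections of a fixed irregular type}

For the rest of the paper $G$ is arbitrary and $m\ge1$. For $Z\subset\Conn_m$, let $Z^\reg$ be the open subset where $A_m$ is regular, and $Z^\sing$ its complement.

Fix $Q$ and $w$ as in Theorem \ref{types}. For $r\ge0$ let $W_r\subset W$ be the stabilizer of all $Q_s$ with $s>r$. It is the Weyl group of their common centralizer, and $w$ normalizes it. Put
\[D_r=(\ft/W_r)^{\zeta_r^{-1}w},\qquad N(Q)=\sum_{0<r\le m}\dim D_r.\]

\begin{lem}\label{count}
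We have $N(Q)=m\dim\fb-\frac12(\Irr(Q)-\df(Q))$.
\end{lem}

\begin{proof}
Choose homogeneous coordinates on $\ft/W_r$, of degrees $d_i$, in which $w$ acts on points by $\diag(\zeta_{a_i})$. Then $\dim D_r$ is the number of $i$ with $rd_i-a_i\in\Z$. Let $\theta(r)$ be the sum of the fractional parts of the numbers $rd_i-a_i$. The function $\theta$ is right continuous and piecewise linear. Its derivative $\sum d_i$ equals $\dim\ft$ plus the number of positive roots of $W_r$, so the integral of the derivative over $[0,m]$ is $m\dim\fb-\frac12\Irr(Q)$.

Just to the left of $r>0$, the group $W_r$ is replaced by the stabilizer $W'$ of $Q_r$ in $W_r$. The map $\ft/W'\to\ft/W_r$ commutes with $\zeta_r^{-1}w$ and is \'etale at the image of $Q_r$, which is a fixed point. Comparing tangent spaces, we see that $W'$ and $W_r$ give the same numbers $rd_i-a_i$ modulo $\Z$. So $\theta$ drops by exactly $\dim D_r$ at $r$, and
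\[N(Q)=m\dim\fb-\tfrac12\Irr(Q)+\theta(0)-\theta(m).\]
Now $\theta(m)=0$, because $W_m=W$. The action of $w$ on $\ft/W_0$ is defined over $\mathbb R$, so its eigenvalues are stable under inversion. This gives $\theta(0)=\frac12\df(Q)$.
\end{proof}

Theorem \ref{types} follows from three propositions.

\begin{prop}\label{upper}
The set $Z_Q$ is closed, and each of its components has codimension at most $N(Q)$.
\end{prop}

\begin{prop}\label{regular}
The set $Z_Q^\reg$ is non-empty and irreducible, of codimension $N(Q)$.
\end{prop}

\begin{prop}\label{singular}
Let $Z\subset\Conn_m$ be non-empty and closed. Suppose that $g\cdot A\in Z$ whenever $A\in Z$, $g\in G(F)$ and $g\cdot A\in\Conn_m$. Then $\codim Z^\sing>\codim Z$.
\end{prop}

Indeed, the last two give $\codim Z_Q^\sing>\codim Z_Q=N(Q)$. By the first, no component of $Z_Q$ lies in $Z_Q^\sing$. So $Z_Q$ is the closure of $Z_Q^\reg$, and Lemma \ref{count} gives the codimension.

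The proofs use two standard lemmas. Let $\chi:\g\to\g\git G=\ft/W$ be the adjoint quotient. We may regard an irregular type as a $G$-conjugacy class of sums $\sum_{s>0}Q_st^{-s}$ with commuting semisimple coefficients.

\begin{lem}\label{leading}
Let $r>0$.

{\rm(a)} If $A$ has order $\le r$ and irregular type $Q$, then $Q$ has order $\le r$ and $\chi(Q_r)=\chi(A_r)$.

{\rm(b)} Let $X\in\g$ be semisimple, with centralizer $H\subset G$. If an $H$-connection $P$ has irregular type $Q'$ of order $<r$, then the $G$-connection $Xt^{-r}+P$ has irregular type $Xt^{-r}+Q'$. The latter determines $Q'$ up to conjugation by $H$.
\end{lem}

\begin{proof}
(a) We argue as in \cite[Lemma 3]{FZ}. Suppose that $P$ and $t^\eta\cdot P$ both have order $\le r$. Their coefficients at $t^{-r}$ lie in the two opposite parabolic subalgebras defined by $\eta$ and have the same Levi component. So they have the same image under $\chi$. By the Cartan decomposition, the same is true for any two gauge equivalent connections of order $\le r$. Apply this to $A$ and its canonical form. If the order $r'$ of $Q$ exceeded $r$, we would get $\chi(Q_{r'})=0$, which is impossible. So $r'\le r$, and $\chi(Q_r)=\chi(A_r)$.

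(b) Gauge transformations with values in $H$ commute with adding $Xt^{-r}$. An element of $G$ which conjugates $Xt^{-r}+Q'$ to another sum of this form fixes $X$.
\end{proof}

Let $H$ be a Levi subgroup of $G$, and $\vartheta$ an automorphism of finite order of its Lie algebra $\h$. For a $\vartheta$-stable subspace $V\subset\h$, let $\cL(V,\vartheta)$ be the space of Puiseux series $\sum A_st^{-s}$ with $A_s\in V$ and $\vartheta A_s=\zeta_sA_s$. A subscript $<r$ means that only indices $s<r$ occur.

\begin{lem}\label{slice}
Let $b\in\cL(\h,\vartheta)$ have order $\le r$, where $r>0$, and put $a=b_r$. Let $\fm,\fs\subset\h$ be $\vartheta$-stable subspaces such that $(\xi,x)\mapsto[\xi,a]+x$ is a bijection $\fm\oplus\fs\to\h$. Then $(\xi,P)\mapsto\exp(\xi)\cdot P$ is a bijection
\[\cL(\fm,\vartheta)_{<0}\times\bigl(b+\cL(\fs,\vartheta)_{<r}\bigr)\longrightarrow b+\cL(\h,\vartheta)_{<r},\]
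and it is a limit of isomorphisms between finite-dimensional truncations. The same holds with $V\otimes R\ls u$ in place of $\cL(V,\vartheta)$, if the hypothesis is satisfied over $R$.
\end{lem}

\begin{proof}
For $k>0$, the coefficient of $t^{k-r}$ in $\exp(\xi)\cdot P$ is $[\xi_{-k},a]+P_{r-k}$ plus a polynomial in the $\xi_{-j}$ and $P_{r-j}$ with $0<j<k$. The derivative term contributes only to this polynomial, because $r>0$. So the map can be inverted one coefficient at a time.
\end{proof}

Over $\C$, a suitable $\fm$ exists as soon as $\h=\fs\oplus[\h,a]$: take a $\vartheta$-stable complement to the centralizer of $a$. The lemma then has the following consequence. The connections of a given irregular type form an irreducible closed subset of codimension $c$ in $b+\cL(\fs,\vartheta)_{<r}$ if and only if they do so in $b+\cL(\h,\vartheta)_{<r}$.

\section{Proof of Proposition \ref{upper}}

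For $r>0$, say that a connection \emph{agrees with $Q$ above $r$} if its irregular type has a representative $Q'$ with coefficients in $\ft$ such that $Q'_s=Q_s$ for all $s>r$. This representative is unique up to $W_r$. We denote by $\varphi_r$ the image of $Q'_r$ in $\ft/W_r$. These definitions and the next lemma do not use \eqref{galois}.

\begin{lem}\label{special}
Let $A\in\g(R\ls u)$. If the generic fiber of $A$ agrees with $Q$ above $r$, then so does the special fiber. Moreover, $\varphi_r$ of the generic fiber lies in $(\ft/W_r)(R)$ and reduces to $\varphi_r$ of the special fiber.
\end{lem}

\begin{proof}
We use induction, for all $G$ at once, on the number of $s>r$ with $Q_s\ne0$. If there are none, then by Lemma \ref{extend} we may assume that $A$ has order $\le r$. By Lemma \ref{leading}(a), in both fibers $\varphi_r$ is given by $\chi(A_r)\in(\ft/W)(R)$.

Otherwise let $Xt^{-s}$ be the top term of $Q$, and $H$ the centralizer of $X$. By Lemma \ref{extend} we may assume that $A$ has order $\le s$. Then $a=A_s\in\g(R)$ satisfies $\chi(a)=\chi(X)$. So its reduction is conjugate to $X+x$ for some nilpotent $x\in\h(\kappa)$. The action map $G\times\h\to\g$ is smooth along $G\times\{X+x\}$. By Hensel's lemma, after conjugating by $G(R)$ we may assume that $a\in\h(R)$ and that $a$ reduces to $X+x$. The image of $a$ in $(\h\git H)(R)$ lies in a finite fiber of $\h\git H\to\g\git G$, so it is constant. Hence $a-X$ is nilpotent.

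The operator $\ad a$ is invertible on $\fm\otimes R$, where $\fm=[\g,X]$. By Lemma \ref{slice} with $\fs=\h$, we may assume that $A=Xt^{-s}+P$, where $P\in\h(R\ls u)$ has order $\le s$ and $P_s=a-X$. By Lemma \ref{leading}(a), both fibers of $P$ have irregular types of order $<s$. By Lemma \ref{leading}(b), the generic fiber of $P$ agrees with $Q-Xt^{-s}$ above $r$. The group $W_r$ is the same for $(H,Q-Xt^{-s})$ as for $(G,Q)$. Now apply the induction hypothesis to $P$, and then Lemma \ref{leading}(b) again.
\end{proof}

Let $S=\Conn_m/t^N\g(\OO)$ with $N$ large, and let $S^r$ be the set of points of the scheme $S$ at which the connection agrees with $Q$ above $r$. The irregular type $Q'$ at any point satisfies \eqref{galois} for some $w'\in W$. So its exponents are multiples of $\epsilon=1/|W|$. Furthermore, if $Q'_s=Q_s$ for $s>r$, then $w'\in wW_r$, and therefore $\varphi_r$ takes values in $D_r$. We obtain a chain
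\[S=S^m\supset S^{m-\epsilon}\supset\dots\supset S^0,\]
in which $S^{r-\epsilon}$ is the fiber of $\varphi_r:S^r\to D_r$ over the image of $Q_r$, and $S^0$ is the locus of irregular type $Q$.

Suppose that $S^r$ is closed. By Lemma \ref{special}, we can apply Lemma \ref{valuative} to each of its components $Z$. Thus $S^{r-\epsilon}\cap Z$ is closed, and its components have codimension at most $\dim D_r$ in $Z$. Proposition \ref{upper} follows by descending induction on $r$.

\section{Proof of Proposition \ref{regular}}

We compute the strata in spaces of opers. The induction passes to Levi subgroups, so we need a twisted version of these spaces.

Let $H$ be a Levi subgroup of $G$, and $\tau$ an automorphism of $\h$ of finite order which fixes a principal $\mathfrak{sl}_2$-triple $\{e,2\rho,f\}$. Put
\[\Op(\h,\tau)=f+\cL(\h^e,\tau).\]
Choose a basis $e_i$ of the centralizer $\h^e$, consisting of eigenvectors of $\tau$, with $[\rho,e_i]=(d_i-1)e_i$. Let $\Op_{\le r}$ (resp.\ $\Op_{<r}$) be the set of $f+\sum v_ie_i$ in which each $v_i$ has order $\le rd_i$ (resp.\ $<rd_i$). For rational $r$ we have
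\begin{equation}\label{shear}
t^{r\rho}\cdot\Bigl(f+\sum v_ie_i\Bigr)=t^{-r}\Bigl(f+\sum t^{rd_i}v_ie_i\Bigr)-r\rho.
\end{equation}
Thus $t^{r\rho}$ identifies $\Op(\h,\tau)$ with $t^{-r}f-r\rho+\cL(\h^e,\vartheta)$, where
\[\vartheta=\tau\circ\Ad\exp(-2\pi\sqrt{-1}\,r\rho).\]

By Kostant's theorem \cite{Ko}, the map $f+\h^e\to\h\git H$ is an isomorphism, and every $a\in f+\h^e$ is regular and satisfies $\h=\h^e\oplus[\h,a]$. So for $r>0$, the coefficient of $t^{-r}$ in \eqref{shear} defines a surjection
\[\pi_r:\Op_{\le r}\longrightarrow(f+\h^e)^{\zeta_r^{-1}\vartheta}\cong(\h\git H)^{\zeta_r^{-1}\tau},\]
whose fibers are translates of $\Op_{<r}$. By Lemma \ref{leading}(a), the irregular type of $A\in\Op_{\le r}\setminus\Op_{<r}$ has order exactly $r$, and its top coefficient maps to $\pi_r(A)$. The irregular type of $A\in\Op_{\le0}$ is zero.

Now let $Q$ be an irregular type for $H$ which satisfies \eqref{galois} for some automorphism $w\in\Ad(H)\tau$. Let $H_r\subset H$ be the centralizer of the $Q_s$ with $s>r$, and put $D_r=(\h_r\git H_r)^{\zeta_r^{-1}w}$. For $H=G$ and $\tau=1$ this is our earlier definition.

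\begin{lem}\label{opers}
If $Q$ has order $\le r_0$, where $r_0>0$, then the elements of $\Op(\h,\tau)$ of irregular type $Q$ form a non-empty irreducible closed subset of $\Op_{\le r_0}$, of codimension $\sum_{0<s\le r_0}\dim D_s$.
\end{lem}

\begin{proof}
We use induction on the number of terms of $Q$. If $H_s=H$, then $D_s$ is the target of $\pi_s$. This settles the case $Q=0$, in which the subset is $\Op_{\le0}$.

Let $Q$ have order exactly $r>0$. Then our subset lies in the fiber $\Phi$ of $\pi_r$ over the image of $Q_r$. This fiber is an affine subspace of $\Op_{\le r_0}$ of codimension $\sum_{r\le s\le r_0}\dim D_s$. We have
\[t^{r\rho}\cdot\Phi=at^{-r}-r\rho+\cL(\h^e,\vartheta)_{<r},\]
where $a\in f+\h^e$ and $\vartheta a=\zeta_ra$. Let $a=X+f'$ be the Jordan decomposition. After conjugating $Q$ and $w$ by $H$, we may assume that $Q_r=X$.

Let $H'\subset H$ be the centralizer of $X$. Both $X$ and $f'$ are $\zeta_r$-eigenvectors of $\vartheta$, and $f'$ is a regular nilpotent element of $\h'$. By the graded Jacobson--Morozov theorem, it lies in a triple $\{e',2\rho',f'\}$ in $\h'$ with $\vartheta\rho'=\rho'$ and $\vartheta e'=\zeta_r^{-1}e'$. This triple is fixed by the automorphism
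\[\tau'=\vartheta\circ\Ad\exp(2\pi\sqrt{-1}\,r\rho')\]
of $\h'$, which has finite order. By \eqref{shear},
\[t^{r\rho'}\cdot\bigl(Xt^{-r}+\Op(\h',\tau')_{<r}\bigr)=at^{-r}-r\rho'+\cL(\h'^{e'},\vartheta)_{<r}.\]

Both $\h^e$ and $\h'^{e'}$ are $\vartheta$-stable complements to $[\h,a]$. So we can apply Lemma \ref{slice} twice, with the same target $at^{-r}+\cL(\h,\vartheta)_{<r}$. Together with Lemma \ref{leading}(b), this reduces the assertion for the locus of type $Q$ in $\Phi$ to the assertion for the locus of type $Q'=Q-Xt^{-r}$ in $\Op(\h',\tau')_{<r}$.

The element $w\vartheta^{-1}\in\Ad(H)$ fixes $X$, so $w$ restricts to an element of $\Ad(H')\tau'$. Hence the induction hypothesis applies to $Q'$, with the same spaces $D_s$ for $s<r$. Since $\Op_{<r}=\Op_{\le r'}$ for $r'$ slightly less than $r$, it gives a non-empty irreducible closed subset of codimension $\sum_{0<s<r}\dim D_s$.
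\end{proof}

Take $H=G$, $\tau=1$ and $r_0=m$. Let $a\in f+\g^e$ be the element with $\chi(a)=\chi(Q_m)$. By Lemma \ref{opers}, the locus of type $Q$ in the fiber of $\pi_m$ over $a$ is non-empty and irreducible, of codimension $N(Q)-\dim\ft$. By Lemma \ref{slice}, the same holds for the locus of type $Q$ in $at^{-m}+t^{1-m}\g(\OO)$. This locus is the fiber over $a$ of the $G$-equivariant map $Z_Q^\reg\to\g$, $A\mapsto A_m$. By Lemma \ref{leading}(a), the image of that map is the orbit of $a$, which has codimension $\dim\ft$ in $\g$. Proposition \ref{regular} follows.

\section{Proof of Proposition \ref{singular}}\label{s:sing}

For $A\in\Conn_m$, consider the deformed affine Springer fiber of \cite{FZ},
\[Y_A=\{gG(\OO)\in\Gr\mid g^{-1}\cdot A\in\Conn_m\}.\]
Let $Y_A^\sing$ be the subset where $(g^{-1}\cdot A)_m$ is not regular. For nilpotent $A_m$, the next lemma is implicit in \cite[\S3]{FZ}, which adapts an argument of Kazhdan and Lusztig \cite[\S4]{KL}. Only the existence of a regular point is stated there, so we give a proof.

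\begin{lem}\label{springer}
We have $\dim Y_A^\sing<\dim Y_A<\infty$.
\end{lem}

\begin{proof}
We first reduce to the case of nilpotent $A_m$. Let $X$ be the semisimple part of $A_m$, and $H$ its centralizer. By Lemma \ref{slice} we may assume that $A=Xt^{-m}+P$, with $P\in t^{-m}\h(\OO)$ and $P_m$ nilpotent. By Lemmas \ref{leading}(a) and \ref{slice}, any point of $Y_A$ has a representative $g$ such that $A'=g^{-1}\cdot A$ is of the same form $Xt^{-m}+P'$.

In a faithful representation we have $t\partial_tg=gA'-Ag$. Suppose that $g$ has a non-zero block between the eigenspaces of $X$ with eigenvalues $c'\ne c$. Its first non-zero coefficient $g_0$ satisfies $g_0(c'+P'_m)=(c+P_m)g_0$, which is impossible. So $g\in H(F)$, and $Y_A$ is the fiber $Y_P$ for the group $H$. The regular points correspond, since $X+P'_m$ is regular in $\g$ exactly when $P'_m$ is regular in $\h$.

Each connected component of the affine Grassmannian of $H$ is, topologically, a translate of the affine Grassmannian of the simply connected cover of $[H,H]$. The central part of the connection plays no role. So we may assume that $G$ is semisimple and simply connected and that $A_m$ is nilpotent.

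Let $\Fl$ be the affine flag variety. Let $X_A\subset\Fl$ be the set of pairs consisting of a point of $Y_A$ and a Borel subalgebra containing the corresponding leading coefficient. We use two results of Frenkel and Zhu \cite[Propositions 6 and 7, \S4]{FZ}:
\begin{enumerate}
\item $\dim Y_A\le(m+1)\dim\g$;
\item the image of $H_*(X_A)\to H_*(\Fl)$ is stable under the affine Weyl group $W_{\mathrm{aff}}$.
\end{enumerate}
Put $d=\dim X_A$. The map $X_A\to Y_A$ is surjective, and its fibers over $Y_A^\sing$ have positive dimension. So $\dim Y_A^\sing<d$, and it remains to show that $\dim Y_A\ge d$.

The group $W_{\mathrm{aff}}$ acts on $H^*(\Fl,\mathbb R)$ by ring automorphisms, and on $H^2(\Fl,\mathbb R)$ by the usual action on affine weights. Let $\omega$ be the pullback of an ample class on $\Gr$. Its translates under the coroot lattice form a lattice in the affine space $\omega+\ft_{\mathbb R}^*$, and this affine space contains ample classes on $\Fl$. Let $X_1\subset X_A$ be an irreducible closed subvariety of dimension $d$. The polynomial $\beta\mapsto\langle\beta^d,[X_1]\rangle$ is not identically zero on $\omega+\ft_{\mathbb R}^*$, so it is non-zero at some point of the lattice. Hence $\langle\omega^d,\gamma[X_1]\rangle\ne0$ for some $\gamma\in W_{\mathrm{aff}}$.

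By (2), $\gamma[X_1]$ is a linear combination of classes of $d$-dimensional subvarieties of $X_A$. One of them pairs non-trivially with $\omega^d$, and its image in $\Gr$ has dimension $d$.
\end{proof}

We now pass from $Y_A$ to $\Conn_m$. For a coweight $\eta$, let $\Gr^\eta$ be the $G(\OO)$-orbit of $t^\eta$, and $G_\eta\subset G(\OO)$ the stabilizer of this point, which is connected. Put
\[\Lambda_\eta=\{A\in\Conn_m\mid t^{-\eta}\cdot A\in\Conn_m\}.\]
This is a linear subspace of codimension $\dim\Gr^\eta=\dim\Gr^{-\eta}$. The map $A\mapsto t^{-\eta}\cdot A$ is an affine isomorphism $\Lambda_\eta\to\Lambda_{-\eta}$, so it preserves codimension in $\Conn_m$.

Let $V\subset\Lambda_\eta$ be irreducible, closed and $G_\eta$-stable. Then
\[\widetilde V=G(\OO)\cdot(V\times\{t^\eta\})\subset\Conn_m\times\Gr^\eta\]
is irreducible and has the same codimension as $V$. Its image in $\Conn_m$ is $G(\OO)\cdot V$. If $d(V)$ is the dimension of the general fiber of this projection, then
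\begin{equation}\label{codim}
\codim\bigl(G(\OO)\cdot V\bigr)=\codim V-\dim\Gr^\eta+d(V).
\end{equation}

Let $Z_1$ be a component of $Z^\sing$; it is stable under $G(\OO)$. For each $\eta$, the irreducible components of
\[\{(A,y)\in Z_1\times\Gr^\eta\mid y\in Y_A\}\]
are the sets $\widetilde V$, where $V$ runs over the components of $Z_1\cap\Lambda_\eta$. For each such $V$ there is a dense open subset of $Z_1$ over which the fibers of $\widetilde V$ are either all empty or all of dimension $d(V)$. By the Baire category theorem, some $A\in Z_1$ lies in all of these countably many open sets.

Since $Y_A$ is finite-dimensional, some $\widetilde V$ has a fiber of dimension $\dim Y_A$ over $A$. For this $V$, the set $G(\OO)\cdot V$ is dense in $Z_1$ and $d(V)=\dim Y_A$. After translating $A$ by $G(\OO)$, we may assume that $A\in V$.

Put $V'=t^{-\eta}\cdot V\subset\Lambda_{-\eta}$ and $A'=t^{-\eta}\cdot A$. The set $V'$ is $G_{-\eta}$-stable, and it lies in $Z$ by hypothesis. Every point $(P,gG(\OO))$ of $\widetilde{V'}$ satisfies $g^{-1}\cdot P\in Z_1$. So the fiber of $\widetilde{V'}$ over $A'$, which is non-empty, lies in $Y_{A'}^\sing$. Since $Y_{A'}=t^{-\eta}Y_A$, Lemma \ref{springer} gives
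\[d(V')\le\dim Y_{A'}^\sing<\dim Y_{A'}=d(V).\]
Applying \eqref{codim} to $V$ and to $V'$, we obtain
\[\codim Z\le\codim\bigl(G(\OO)\cdot V'\bigr)<\codim\bigl(G(\OO)\cdot V\bigr)=\codim Z_1.\]
This proves Proposition \ref{singular}, and with it Theorem \ref{types}.

\end{document}
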